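\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[3D Euler on Domains with Edges and Vertices]{Classical Solutions for the 3D Euler Equations on Domains with Edges and Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the curvilinear polyhedra in $\R^3$ on which the incompressible Euler equations are locally well-posed in some class $C^{1,\alpha}$: every edge must be acute, or else right-angled with constant normals. In any tetrahedron without obtuse dihedral angles, an open and dense set of smooth data blows up in finite time. In a closed circular cylinder, there are polynomial data for which no solution with bounded vorticity exists on any time interval.
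\end{abstract}
\maketitle

\section{Introduction}

The motion of an ideal incompressible fluid filling a container $\Omega\subset\R^3$ is governed by
\[
\begin{dcases}
\partial_t u+u\cdot\nabla u+\nabla p=0,\quad \dv u=0 & \Omega\times[0,T]\\
u\cdot\nu=0 & \partial\Omega\times[0,T]\\
u=u_0 & t=0.
\end{dcases}\qquad (Eu)
\]
Here $\nu$ is the outer unit normal, and we write $\omega=\curl u$. A vector field is \emph{tangent} if its normal component vanishes on the smooth part of $\partial\Omega$. A \emph{datum} is a tangent, divergence-free field. For $0<\alpha<1$, a \emph{$C^{1,\alpha}$ solution} is a solution with
$$u\in C([0,T];C^1(\Ob))\cap L^\infty(0,T;C^{1,\alpha}(\Ob)).$$

Such solutions exist for a short time when $\partial\Omega$ is smooth. Most containers, however, have edges, and there the elliptic estimates behind the classical theory may fail. In this paper we decide which edges are allowed, within the following class of domains.

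\begin{definition}[\textbf{Curvilinear Polyhedra}]\label{domains}
A bounded Lipschitz domain $\Omega$ is a curvilinear polyhedron if near each $x\in\partial\Omega$ there is a $C^\infty$ diffeomorphism $Y$, with $Y(x)=0$ and $DY(x)=I$, which locally maps $\Omega$ onto one of these cones:
\begin{enumerate}
\item a half-space;
\item a wedge of opening $\theta(x)\in(0,2\pi)\setminus\{\pi\}$;
\item the cone over a simple spherical polygon with at least three corners.
\end{enumerate}
The connected components of the three corresponding subsets of $\partial\Omega$ are the \emph{faces}, \emph{edges}, and \emph{vertices}. An edge is \emph{acute} if $\sup\theta<\pi/2$ along it, and \emph{right} if $\theta\equiv\pi/2$. A right edge is \emph{straight} if the normals $\nu_1,\nu_2$ of the adjacent faces are constant along it.
\end{definition}

\begin{theorem}\label{main}
For a curvilinear polyhedron $\Omega$, the following are equivalent.
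\begin{enumerate}[label=(\roman*)]
\item For some $\alpha\in(0,1)$, every datum in $C^\infty(\Ob)$ admits a $C^{1,\alpha}$ solution on some time interval.
\item Every edge of $\Omega$ is either acute, or right and straight.
\end{enumerate}
If (ii) holds, there is $\alpha_0(\Omega)>0$ such that for $0<\alpha<\alpha_0$, every datum $u_0\in C^{1,\alpha}(\Ob)$ admits a unique $C^{1,\alpha}$ solution. Its maximal time of existence satisfies
$$T^*\gtrsim\|u_0\|_{C^{1,\alpha}}^{-1},$$
and if $T^*<\infty$, then $\int_0^{T^*}\|\omega(t)\|_{L^\infty}\,dt=\infty$.
\end{theorem}

For a polyhedron with flat faces, (ii) says that no dihedral angle exceeds $\pi/2$. Among the Platonic solids, it selects the tetrahedron and the cube. It holds for a solid spherical cap smaller than a half-ball, but fails for the half-ball and for the closed circular cylinder. On cylinders, existence is restored by a condition on the datum along the two rims, and it can fail badly without one. Below, $z=x_3$ and $\bar u=(u_1,u_2)$.

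\begin{theorem}\label{cylinder}
Let $\Omega=\Sigma\times(0,h)$, with $\Sigma\subset\R^2$ a smooth bounded domain.
\begin{enumerate}
\item The conclusions of Theorem \ref{main} on existence, uniqueness, and $T^*$ hold for every $\alpha\in(0,1)$ and every datum $u_0\in C^{1,\alpha}(\Ob)$ with
\begin{equation}\label{rim}
\partial_z\bar u_0=0\quad\text{on }\partial\Sigma\times\{0,h\}.
\end{equation}
Conversely, if a $C^{1,\alpha}$ solution exists, then \eqref{rim} holds at every rim point at which $u_0$ and the curvature of $\partial\Sigma$ are both nonzero.
\item Let $\Sigma$ be the unit disc and let $u_0=u_\varphi(r,z)e_\varphi\in C^\infty(\Ob)$. Suppose that $\partial_r(ru_\varphi)^2$ and $\partial_z(ru_\varphi)^2$ are nonzero at $(r,z)=(1,0)$; for example,
$$u_0=(1+x_3)(-x_2,x_1,0).$$
Then for no $T>0$ does $(Eu)$ have a weak solution $u\in C_w([0,T];L^2(\Omega))$ with $\omega\in L^\infty(\Omega\times(0,T))$.
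\end{enumerate}
\end{theorem}

Our last result shows that on many of the domains in Theorem \ref{main}, finite-time blow-up is generic.

\begin{theorem}\label{blowup}
Let $\Omega$ satisfy (ii), let $0<\alpha<\alpha_0$, and let $x_*$ be a vertex at which at least two of the dihedral angles are acute. For any datum $u_0\in C^{1,\alpha}(\Ob)$, the matrix $\nabla u_0(x_*)$ has real eigenvalues $a_1\le a_2\le a_3$. If $a_1<a_2$, then
\begin{equation}\label{lifespan}
T^*\le\int_0^{1/|a_1|}\det\big(I+s\nabla u_0(x_*)\big)^{-2/3}\,ds<\infty.
\end{equation}
The condition $a_1<a_2$ defines an open and dense set of data, both in $C^{1,\alpha}(\Ob)$ and in $C^\infty(\Ob)$. Every tetrahedron without obtuse dihedral angles has such a vertex.
\end{theorem}

This singularity is produced by the vertex, and the theorem makes no claim about smooth domains.

Our strategy comes from the work of Novack and Vasseur \cite{NV} on the quasi-geostrophic system in a cylinder. They obtain elliptic regularity up to the edges under compatibility conditions. Using that trajectories neither reach nor leave the boundary, they then run a fixed-point argument in a class where those conditions persist. For $(Eu)$ we compute the compatibility conditions on a general edge and test them against the evolution. Condition (ii) describes exactly when they impose no restriction on the data.

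\subsection{Previous Results}

The local theory on smooth bounded domains is due to Ebin and Marsden \cite{EM}, Bourguignon and Brezis \cite{BB}, and Temam \cite{Tem}. The vorticity criterion goes back to Beale, Kato, and Majda \cite{BKM}. In the plane, the angle $\pi/2$ appears in the uniqueness theory for bounded vorticity; see Bardos, Di Plinio, and Temam \cite{BDT} and Lacave, Miot, and Wang \cite{LMW}.

The three-dimensional results known to us concern special geometries. Zaj\k{a}czkowski \cite{Zaj} treated an inflow problem with dihedral angles $\pi/n$. Elgindi and Jeong proved local existence and blow-up for axisymmetric flows in a domain with a circular edge \cite{EJaxi}. In the work closest to ours \cite{EJoct}, they proved local well-posedness for H\"older vorticity in the cone $\{0<x_3<x_2<x_1\}$, a fundamental domain of the octahedral reflection group. They also obtained blow-up there from smooth data, by means of a closed ODE at the apex. Theorem \ref{main} requires no symmetry or reflection group, allows curved faces and variable angles, and gives a necessary and sufficient condition. The mechanism in Theorem \ref{blowup} is that of \cite{EJoct}; we extend it to general vertices and obtain the explicit generic criterion \eqref{lifespan}. The ODE is the restricted Euler system studied by Vieillefosse \cite{Vie}, Cantwell \cite{Can}, and Liu and Tadmor \cite{LT}. Singularities without corners, from carefully designed data, were constructed by Elgindi \cite{Elg} and by Chen and Hou \cite{CH1,CH2}, among others.

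The geometry in Theorem \ref{cylinder}(2) is that of Luo and Hou \cite{LH}, with a solid lid replacing the plane of symmetry. Its proof uses a version of the key lemma of Kiselev and \v{S}ver\'ak \cite{KS}, in a contradiction argument in the spirit of \cite{EJill}. For elliptic problems on polyhedra we refer to \cite{Dau,MR}. Our estimates use Simon's scaling method \cite{Sim}. Spectral gaps of the kind in Lemma \ref{gap} are familiar from the theory of free boundary minimal surfaces (see Edelen and Li \cite{EL}), and we claim no novelty for that lemma.

Section 2 contains the elliptic theory, and Section 3 the construction of solutions. The nonexistence results are proved in Section 4 and the blow-up in Section 5. An a priori estimate valid for arbitrary openings is deferred to the appendix.

\section{A Div-Curl Problem with Edge Conditions}

\subsection{A Simple Case}\label{simple}

Let $K=\{0<\vartheta<\theta\}$ be a wedge, in cylindrical coordinates $(r,\vartheta,s)$ about its axis $\R\tau$. Two things can prevent a tangent field with smooth divergence and curl from being $C^{1,\alpha}$.

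The first is the field $\nabla(r^{\pi/\theta}\cos(\pi\vartheta/\theta))$. It is tangent, divergence-free and curl-free, and it is homogeneous of degree $\pi/\theta-1$. For acute $\theta$ and small $\alpha$ it is harmless.

The second is algebraic. Let $e_i\perp\tau$ be the unit vector along the $i$-th face. The linear fields
$$\xi,\qquad (m\cdot\xi)\tau\quad(m\in\R^3),\qquad(\nu_1\cdot\xi)e_2$$
are tangent, and their curls are $0$, $m\times\tau$, and $\pm\cos\theta\,\tau$. Define
$$\mathcal R(K)=\{(\dv L,\curl L):\ L\text{ linear and tangent to }K\}.$$
Then $\mathcal R(K)=\R\times\R^3$ for an acute wedge, and clearly also for a half-space and for $\R^3$. For a right wedge these fields give only $\R\times\tau^\perp$. The missing direction leads to a compatibility condition, which on a curved edge takes the following form.

On a right edge, put $\tau=\nu_1\times\nu_2$. Let $\kappa=\partial_\tau\tau$ be the curvature vector, and call $\varpi=\nu_2\cdot\partial_\tau\nu_1$ the \emph{twist}. The edge is \emph{untwisted} if $\varpi\equiv0$. In that case $\partial_\tau\nu_i=-(\kappa\cdot\nu_i)\tau$, so a right edge is straight exactly when $\varpi\equiv0$ and $\kappa\equiv0$. The rims of a cylinder are untwisted.

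\begin{lemma}\label{edgeid}
Let $u$ be a $C^1$ tangent field near a point of a right edge, and $\omega=\curl u$. On the edge,
\begin{equation}\label{twist}
\omega\cdot\tau=2\varpi\,(u\cdot\tau).
\end{equation}
If the edge is untwisted, then also
\begin{equation}\label{stretch}
\tau\cdot(\omega\cdot\nabla u)=(u\cdot\tau)(\omega\cdot\kappa).
\end{equation}
\end{lemma}

\begin{proof}
On the edge, $u=(u\cdot\tau)\tau$, and $\nu_2$ is tangent to the first face. Differentiate $u\cdot\nu_1=0$ in the direction $\nu_2$ and use the symmetry of the second fundamental form. This gives $\nu_1\cdot\partial_{\nu_2}u=-\varpi(u\cdot\tau)$. Likewise $\nu_2\cdot\partial_{\nu_1}u=\varpi(u\cdot\tau)$, and subtracting gives \eqref{twist}. The antisymmetric part of $\nabla u$ annihilates $\omega$, so $\tau\cdot(\omega\cdot\nabla u)=\omega\cdot\partial_\tau\big((u\cdot\tau)\tau\big)$. When $\omega\cdot\tau=0$, this is \eqref{stretch}.
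\end{proof}

\subsection{Known Results and Definitions}

\begin{definition}[\textbf{Admissible Domains}]
A curvilinear polyhedron is admissible if each of its edges is either acute, or right and untwisted.
\end{definition}

The angles of a spherical $k$-gon sum to more than $(k-2)\pi$. Hence every vertex cone of an admissible domain is trihedral, and near any boundary point the domain has the form $\{y_i>0,\ i\in I_0\}$ in smooth coordinates $y$. The \emph{model cones} of $\Omega$ are $\R^3$, the half-spaces, the wedges at edge points and their limits at the ends of edges, and the vertex cones.

For $x\in\Ob$, let $f_{x,r}$ be the mean of $f$ over $\Omega\cap B_r(x)$, and let $\osc(f;x,r)$ be the quadratic mean of $f-f_{x,r}$ over that set. For an $L^2$ field with divergence in $L^2$, tangency refers to the weak normal trace. We use two known results.

\begin{prop}[\textbf{Gaffney's Inequality} \cite{ABDG,MTV}]\label{gaffney}
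Let $D\subset\R^3$ be a bounded domain which is convex, or which locally has the form $\{y_i>0,\ i\in I_0\}$ in smooth coordinates. If $V$ is tangent and $V,\dv V,\curl V\in L^2(D)$, then $V\in H^1(D)$ and
$$\|V\|_{H^1}\le C(D)\big(\|\dv V\|_{L^2}+\|\curl V\|_{L^2}+\|V\|_{L^2}\big).$$
\end{prop}

\begin{prop}[\textbf{Campanato, John--Nirenberg} \cite{Cam,JN}]\label{campanato}
Let $\Omega$ be a bounded Lipschitz domain, and suppose $\osc(f;x,r)\le r^\mu$ for all $x\in\Ob$ and $r>0$. If $0<\mu<1$, then $[f]_{C^\mu}\le C(\Omega,\mu)$. If $\mu=0$, then the $L^q$ mean of $f-f_{x,r}$ over $\Omega\cap B_r(x)$ is at most $C(\Omega)q$, for $2\le q<\infty$.
\end{prop}

Let $K$ be a Lipschitz cone. Write the Neumann eigenvalues of $K\cap\mathbb S^2$ as $\lambda_j(\lambda_j+1)$ with $\lambda_j\ge0$, and let $\phi_j$ be orthonormal eigenfunctions. We call the $\lambda_j$ the \emph{exponents} of $K$. By separation of variables, an $H^1$ harmonic function on $K\cap B_R$ with zero Neumann data on $\partial K$ expands as
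\begin{equation}\label{expansion}
\sum_jc_j|\xi|^{\lambda_j}\phi_j(\xi/|\xi|).
\end{equation}
The exponents of a wedge are $k\pi/\theta+l$ for integers $k,l\ge0$, with angular factor $\cos(k\pi\vartheta/\theta)$. The terms with $k=0$ are polynomials.

\subsection{Regularity up to Edges and Vertices}

\begin{lemma}\label{gap}
Let $K$ be a model cone of an admissible domain. Every term of \eqref{expansion} with $\lambda_j\le2$ is a polynomial.
\end{lemma}

\begin{proof}
For $\R^3$, a half-space, or a right wedge, even reflection shows that all terms are polynomials. For an acute wedge, $k\geq1$ forces $\lambda_j>2$. So let $K$ be trihedral, and let $H=|\xi|^\lambda\phi$ be a term with $0<\lambda\le2$.

By reflection, $H$ is smooth up to the faces and the right edges. Near a point of an acute edge, let $H_0$ be the average of $H$ in $\vartheta$. It extends to an axisymmetric, weakly harmonic function in a full ball, so it is smooth. The expansion of $H-H_0$ about any nearby edge point contains only exponents at least $\pi/\theta$. Thus its quadratic mean on balls of radius $r$ centered on the edge is $O(r^{\pi/\theta})$. Reflection in the faces and interior estimates give
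$$|D^m(H-H_0)|\lesssim r^{\pi/\theta-m}$$
at distance $r$ from the edge. Consequently $D^2H$ is bounded and $r|D^3H|\to0$ there.

Choose $m\in\{1,2\}$ with $\beta:=\lambda-m\in(-1,0]$, and let $w=|D^mH|^2$. Then $w$ is homogeneous of degree $2\beta$ and $\Delta w=2|D^{m+1}H|^2$. By reflection, $\partial_\nu w=0$ on the faces. Integrate over $K\cap\mathbb S^2$. The bounds above show that the corners contribute nothing, and so
$$\beta(2\beta+1)\int w=\int|D^{m+1}H|^2\ge\int|\partial_{|\xi|}D^mH|^2=\beta^2\int w.$$
If $\beta<0$, then $\beta(\beta+1)<0$ forces $w=0$. If $\beta=0$, then $D^{m+1}H=0$.
\end{proof}

Let $\alpha_0\in(0,1]$ be the largest number such that no model cone has an exponent in $(2,2+\alpha_0)$. It exists because there are finitely many vertices and edges, and $\sup\theta<\pi/2$ on acute edges. For a cylinder, $\alpha_0=1$.

\begin{theorem}[\textbf{Div-Curl Estimates}]\label{divcurl}
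Let $\Omega$ be admissible, let $0<\alpha<\alpha_0$, and let $V\in L^2(\Omega)$ be tangent.
\begin{enumerate}
\item If $\dv V$ and $\curl V$ are bounded, then
$$\sup_{x,r}\osc(\nabla V;x,r)\le C(\Omega)\big(\|\dv V\|_{L^\infty}+\|\curl V\|_{L^\infty}+\|V\|_{L^2}\big).$$
\item Suppose $\dv V,\curl V\in C^\alpha(\Ob)$, and
\begin{equation}\label{compat}
\tau\cdot\curl V=0\ \text{ on right edges},\qquad\curl V=0\ \text{ at vertices}.
\end{equation}
Then $V\in C^{1,\alpha}(\Ob)$ and
$$\|V\|_{C^{1,\alpha}}\le C(\Omega,\alpha)\big(\|\dv V\|_{C^\alpha}+\|\curl V\|_{C^\alpha}+\|V\|_{L^2}\big).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\mu=0$ in case (1) and $\mu=\alpha$ in case (2), and normalize the sum of norms on the right to be at most $1$. By Propositions \ref{gaffney} and \ref{campanato}, it suffices to prove $\osc(\nabla V;x,r)\le Cr^\mu$. We argue by contradiction. Steps 1 and 2 produce a sequence of fields on a model cone, Step 3 uses \eqref{compat}, and Step 4 identifies the limit.

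\smallskip
\noindent\textit{Step 1: Choice of scale.}
If the bound fails, there are normalized fields $V_n$ and radii $\rho_n>0$ such that
$$N_n:=\sup_{x\in\Ob,\ r\ge\rho_n}r^{-\mu}\osc(\nabla V_n;x,r)\to\infty.$$
The $V_n$ are bounded in $H^1$, so each $N_n$ is finite. Choose $x_n$ and $r_n\ge\rho_n$ at which at least half of the supremum is attained. The $H^1$ bound also forces $r_n\to0$. Comparing means on dyadic balls and using Poincar\'e's inequality, we find that the quadratic mean of $|V_n|+|\nabla V_n|$ on any ball of radius at least $r_n$ is
\begin{equation}\label{logbound}
O(N_n|\log r_n|).
\end{equation}

We pass to subsequences freely. Let $x_n\to x_\infty$, and let $Y$ be the chart at $x_\infty$ (a translation if $x_\infty\in\Omega$). It locally maps $\Omega$ to a cone $\{\mathbf n_i\cdot y>0,\ i\in I_0\}$ with linearly independent $\mathbf n_i$. The push-forward $\hat V_n$ of $V_n$ is tangent to this cone. By \eqref{logbound}, on balls of radius comparable to $r_n$ the oscillations of $\nabla\hat V_n$ and $\nabla V_n$ control each other, after a fixed enlargement of the ball, up to an error
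$$O(N_nr_n|\log r_n|)=o(N_nr_n^\mu).$$
Define $\mathcal D$ by $(\mathcal D\hat V)\circ Y=(\dv V,\curl V)$. It is a first-order operator with smooth coefficients, and its principal part at $y=0$ is $(\dv,\curl)$.

We may assume that $\mathbf n_i\cdot Y(x_n)/r_n$ is bounded for $i\in I\subset I_0$ and tends to infinity for $i\in I_0\setminus I$. Choose $z_n=Y(x_n)+O(r_n)$ with $\mathbf n_i\cdot z_n=0$ for $i\in I$. For each fixed $R$ and large $n$, the domain in the variable $\xi=(y-z_n)/r_n$ coincides in $B_R$ with the model cone
$$K=\{\mathbf n_i\cdot\xi>0,\ i\in I\}.$$

\smallskip
\noindent\textit{Step 2: Rescaling.}
Set
$$W_n(\xi)=\frac{(\hat V_n-\ell_n)(z_n+r_n\xi)}{N_nr_n^{1+\mu}},$$
where the affine field $\ell_n$ is chosen so that $W_n$ and $\nabla W_n$ have mean zero on $K\cap B_1$. The definition of $N_n$ and dyadic summation give
\begin{equation}\label{growth}
\limsup_{n\to\infty}R^{-3}\int_{K\cap B_R}|\nabla W_n|^2\le CR^{2\alpha}\qquad(R\ge1).
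\end{equation}
(For $\mu=0$ the growth is only logarithmic.) Thus $W_n$ is bounded in $H^1(K\cap B_R)$ for each $R$. By the choice of $(x_n,r_n)$, there are $R_0,c_0>0$ such that, for large $n$,
\begin{equation}\label{nondeg}
\inf_{A\in\R^{3\times3}}\|\nabla W_n-A\|_{L^2(K\cap B_{R_0})}\ge c_0.
\end{equation}

On the $i$-th face of $K$, the function $\mathbf n_i\cdot W_n$ is affine, and its coefficients are bounded by the trace theorem. Since the $\mathbf n_i$ are independent, we can make $W_n$ tangent by adding an affine field with bounded coefficients. We do so and change $\ell_n$ accordingly. This preserves \eqref{growth} and \eqref{nondeg}. Now $\ell_n$ is tangent to the faces $i\in I$, and its coefficients obey \eqref{logbound}.

It follows that $\mathcal D\ell_n$ varies by $o(N_nr_n^\mu)$ on $B_{Rr_n}(z_n)$. In case (2) the same is true of $\mathcal D\hat V_n$, and in case (1) we have $\mathcal D\hat V_n=o(N_n)$. The rescaled coefficients of $\mathcal D$ converge to those of $(\dv,\curl)$. Hence, in each $L^2(K\cap B_R)$,
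\begin{equation}\label{almostconst}
(\dv W_n,\curl W_n)=c_n+o(1),\qquad c_n=\frac{d_n-\mathcal D\ell_n(z_n)}{N_nr_n^\mu},
\end{equation}
where $d_n=0$ in case (1) and $d_n=\mathcal D\hat V_n(z_n)$ in case (2). By \eqref{growth} the constants $c_n$ are bounded, and we may assume $c_n\to c$.

\smallskip
\noindent\textit{Step 3: The constant $c$ lies in $\mathcal R(K)$.}
By Section \ref{simple}, only two cones need attention.

If $K$ is a right wedge, then $Y^{-1}(z_n)$ lies on a right, untwisted edge. The curl part of $d_n$ is orthogonal to this edge by \eqref{compat}, and so is the curl part of $\mathcal D\ell_n(z_n)$ by \eqref{twist}. In the limit, $c\in\R\times\tau^\perp\subset\mathcal R(K)$.

If $K$ is trihedral, then $z_n=0$ and $\ell_n$ is linear and tangent to $K$. Hence $\mathcal D\ell_n(0)\in\mathcal R(K)$. By \eqref{compat}, $d_n\in\R\times\{0\}\subset\mathcal R(K)$. So $c_n$, and therefore $c$, lie in the linear space $\mathcal R(K)$.

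\smallskip
\noindent\textit{Step 4: The limit.}
Let $W_n\to W$ weakly in $H^1$ and strongly in $L^2$ on bounded subsets of $K$. By Step 3, there is a linear tangent field $L$ such that $W-L$ is tangent, divergence-free and curl-free. As $K$ is convex, $W-L=\nabla H$, where $H$ is harmonic with zero Neumann data. By \eqref{growth} and Poincar\'e's inequality, the quadratic mean of $H$ on $K\cap B_R$ is $O(R^{2+\alpha})$. So \eqref{expansion} contains only exponents at most $2+\alpha$, hence at most $2$. Lemma \ref{gap} shows that $W$ is affine.

Apply Proposition \ref{gaffney} on the convex set $K\cap B_{2R_0}$ to a cutoff of $W_n-W$. By \eqref{almostconst}, $\nabla W_n\to\nabla W$ in $L^2(K\cap B_{R_0})$. This contradicts \eqref{nondeg}.
\end{proof}

\section{Construction of a Classical Solution}

We first record that the flow respects the structure of the boundary. We write $D_t$ for the derivative along trajectories.

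\begin{lemma}\label{flow}
Let $\Omega$ be any curvilinear polyhedron and let $u\in C([0,T];C^1(\Ob))$ be tangent. The flow of $u$ fixes the vertices and preserves each edge, each face, and $\Omega$. If $u$ is a $C^{1,\alpha}$ solution, then $D_t\omega=\omega\cdot\nabla u$ along every trajectory in $\Ob$.
\end{lemma}

\begin{proof}
By continuity, $u$ is parallel to each edge, and so it vanishes at the vertices. Extend $u$ to a Lipschitz field on $\R^3$. Uniqueness for the ODE gives the invariance of the vertices, the edges, the faces, and $\Omega$, in this order.

For a solution, $\Delta p=-\tr(\nabla u)^2$, so $p$ is $C^{2,\alpha}$ in the interior. Thus $D_t\nabla u+(\nabla u)^2+D^2p=0$ along interior trajectories. The antisymmetric part is the vorticity equation. Its time-integrated form extends to $\Ob$ by continuity.
\end{proof}

For the rest of this section, $\Omega$ either satisfies (ii) or is a cylinder, and $0<\alpha<\alpha_0$. Constants depend only on $\Omega$ and $\alpha$. Let $\mathcal T$ be the space of tangent fields in $C^{1,\alpha}(\Ob)$, subject also to \eqref{rim} in the case of a cylinder. Its elements need not be divergence-free.

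As in \cite{EM}, we use a connection for which the faces are totally geodesic. That is, we fix a smooth field $\Gamma$ of symmetric bilinear maps $\R^3\times\R^3\to\R^3$ such that
\begin{equation}\label{Gamma}
\Gamma(a,b)\cdot\nu=b\cdot(a\cdot\nabla)\nu\qquad\text{for $a,b$ tangent to a face.}
\end{equation}
In a chart, $(DY)^{-1}D^2Y$ has this property, and we glue with a partition of unity. For a cylinder we carry out the construction on $\Sigma$. Then $\Gamma(a,b)$ is horizontal, is independent of $z$, and depends only on $\bar a,\bar b$.

Let $\QQ$ be the orthogonal projection of $L^2(\Omega)$ onto gradients, and let $\PP=I-\QQ$. For $u\in\mathcal T$, define
$$\nabla p(u)=-\QQ(u\cdot\nabla u-u\dv u),\qquad F(u)=\Gamma(u,u)-\nabla p(u).$$

\begin{lemma}\label{pressure}
For $u,u'\in\mathcal T$, the field $F(u)$ is tangent, and
\begin{align}
\|F(u)\|_{C^{1,\alpha}}&\le C\|u\|_{C^1}\|u\|_{C^{1,\alpha}},\label{Fhigh}\\
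\|F(u)-F(u')\|_{L^2}&\le C\|u+u'\|_{C^1}\|u-u'\|_{L^2}.\label{Flow}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Gamma}, the continuous field $\Gamma(u,u)+u\cdot\nabla u$ is tangent. Since
$$F(u)=\big(\Gamma(u,u)+u\cdot\nabla u-u\dv u\big)-\PP(u\cdot\nabla u-u\dv u),$$
the field $F(u)$ is tangent in the weak sense, and
$$\dv F(u)=\dv\Gamma(u,u)+\tr(\nabla u)^2-(\dv u)^2,\qquad\curl F(u)=\curl\Gamma(u,u).$$
Estimate \eqref{Fhigh} will follow from Theorem \ref{divcurl} once we check \eqref{compat}.

At a vertex $u=0$, so $\curl\Gamma(u,u)=0$. At a point of a right edge, $\curl\Gamma(u,u)$ depends only on $u$ and $\nabla u$ at that point. We may therefore replace $u$ by its first-order Taylor polynomial in the chart, which is smooth and tangent. Apply \eqref{twist} to the tangent fields $u$ and $\Gamma(u,u)+u\cdot\nabla u$. Differentiating $\omega\cdot\tau=0$ along the edge and using \eqref{stretch}, we get
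\begin{align*}
\tau\cdot\curl\Gamma(u,u)&=-\tau\cdot(u\cdot\nabla\omega-\omega\cdot\nabla u+\omega\dv u)\\
&=2(u\cdot\tau)(\omega\cdot\kappa).
\end{align*}
This vanishes on a straight edge. On the rim of a cylinder, $\kappa$ is parallel to the normal $\nu$ of the lateral wall, while $\partial_\tau u_3=0$ and $\nu\cdot\partial_zu=0$. Therefore
\begin{equation}\label{rimid}
|\omega\cdot\kappa|=|\kappa|\,|\partial_z\bar u|,
\end{equation}
which vanishes for $u\in\mathcal T$. This proves \eqref{Fhigh}.

Next, let $B(a,b)=a\cdot\nabla b-a\dv b$. For $a,b\in\mathcal T$, the field $B(a,b)-B(b,a)=\curl(b\times a)$ is divergence-free. It is tangent because the Lie bracket of tangent fields is tangent. So $\QQ B$ is symmetric, and
$$\nabla p(u)-\nabla p(u')=-\QQ B(u-u',u+u').$$
This gives \eqref{Flow}.
\end{proof}

Fix a nonzero datum $u_0\in\mathcal T$, and let
$$\mathbb X=\big\{u\in C([0,T];C^1(\Ob))\cap L^\infty(0,T;C^{1,\alpha}(\Ob)):\ u(t)\in\mathcal T\text{ for all }t\big\}.$$
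For $u\in\mathbb X$, let $\mathcal S(u)=v$ be the solution of
\begin{equation}\label{linear}
\partial_tv+u\cdot\nabla v+\Gamma(u,v)=F(u),\qquad v(0)=u_0.
\end{equation}

\medskip
\noindent\textbf{Claim 1:} $\mathcal S$ maps $\mathbb X$ into itself.

\begin{proof}
By Lemma \ref{pressure} and interpolation, $F(u)$ is continuous in time with values in $C^1$, and it is bounded in $C^{1,\alpha}$. By Lemma \ref{flow}, \eqref{linear} is a linear ODE along each trajectory, and its solution has the same regularity. Following $v$, $\nabla v$, and the H\"older quotients of $\nabla v$ along the flow gives the usual transport estimate
\begin{multline}\label{tame}
\|v(t)\|_{C^{1,\alpha}}\le\|u_0\|_{C^{1,\alpha}}\\
+C\int_0^t\Big(\|u\|_{C^1}\|v\|_{C^{1,\alpha}}+\|u\|_{C^{1,\alpha}}\|v\|_{C^1}+\|u\|_{C^1}\|u\|_{C^{1,\alpha}}\Big)\,dt'.
\end{multline}
Along a trajectory in a face, \eqref{Gamma} and the tangency of $F(u)$ give
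$$D_t(v\cdot\nu)=-(v\cdot\nu)\,\Gamma(u,\nu)\cdot\nu.$$
So $v$ remains tangent.

For a cylinder we must also propagate \eqref{rim}. On the lids $\partial_zp(u)=0$, and hence $\partial_z\partial_ip(u)=0$ there for $i=1,2$. On the rims $\partial_zu$ is vertical. So along a trajectory in a rim,
$$D_t\partial_z\bar v=-(\partial_zu_3)\,\partial_z\bar v-\Gamma(\bar u,\partial_z\bar v),$$
and $\partial_z\bar v$ remains zero.
\end{proof}

\noindent\textbf{Claim 2:} Let $R=2\|u_0\|_{C^{1,\alpha}}$ and $T=c/R$, with $c$ small. Then $\mathcal S$ has a fixed point in $\mathbb B=\{u\in\mathbb X:\sup_t\|u\|_{C^{1,\alpha}}\le R\}$.

\begin{proof}
By \eqref{tame} and Gr\"onwall's inequality, $\mathcal S(\mathbb B)\subset\mathbb B$ for small $c$. Let $v=\mathcal S(u)$ and $v'=\mathcal S(u')$ with $u,u'\in\mathbb B$. The difference $w=v-v'$ satisfies
$$\partial_tw+u\cdot\nabla w+\Gamma(u,w)=(u'-u)\cdot\nabla v'+\Gamma(u'-u,v')+F(u)-F(u').$$
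The energy estimate and \eqref{Flow} give
$$\sup_t\|w\|_{L^2}\le CRTe^{CRT}\sup_t\|u-u'\|_{L^2}.$$
By interpolation, $\mathbb B$ is closed in $C([0,T];L^2)$. For small $c$, the contraction principle applies.
\end{proof}

\noindent\textbf{Claim 3:} The fixed point is the unique $C^{1,\alpha}$ solution of $(Eu)$. It can be continued as long as $\int\|\omega\|_{L^\infty}\,dt$ stays finite.

\begin{proof}
The fixed point satisfies $\partial_tu+u\cdot\nabla u+\nabla p=0$, with $p=p(u)\in C^{2,\alpha}(\Ob)$. Hence
\begin{equation}\label{riccati}
D_t\nabla u+(\nabla u)^2+D^2p=0\qquad\text{on }\Ob.
\end{equation}
Since $\Delta p=(\dv u)^2-\tr(\nabla u)^2$, the trace of \eqref{riccati} reads $D_t\dv u=-(\dv u)^2$. So $\dv u=0$. Uniqueness follows from the $L^2$ estimate for the difference of two solutions.

The energy is conserved. By Theorem \ref{divcurl}(1) and dyadic summation, for $0<r<1$,
$$|\nabla u(x)|\le Cr^\alpha\|u\|_{C^{1,\alpha}}+C(1+|\log r|)\big(\|\omega\|_{L^\infty}+\|u_0\|_{L^2}\big).$$
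Choosing $r^{-\alpha}=e+\|u\|_{C^{1,\alpha}}$ yields
$$\|u\|_{C^1}\le C\big(1+\|\omega\|_{L^\infty}+\|u_0\|_{L^2}\big)\log\big(e+\|u\|_{C^{1,\alpha}}\big).$$
Insert this in \eqref{tame} with $v=u$. On bounded time intervals, $\|u\|_{C^{1,\alpha}}$ is then controlled by $\int\|\omega\|_{L^\infty}\,dt$. Since $u(t)\in\mathcal T$, Claim 2 continues the solution.
\end{proof}

This proves the existence statements of Theorems \ref{main} and \ref{cylinder}.

\section{Failure of Local Existence}

\subsection{Necessity of the Edge Condition}

Fix $\alpha\in(0,1)$, and suppose that some edge violates (ii). We find a smooth datum with no $C^{1,\alpha}$ solution. There are three cases:
\begin{enumerate}[label=(\alph*)]
\item the edge is right and untwisted, and $\kappa(x_0)\neq0$ at some point $x_0$;
\item the edge is right, and $\varpi(x_0)\ne0$ at some point $x_0$;
\item the edge is neither right nor acute.
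\end{enumerate}

\begin{proof}[Case (a)]
For any $C^{1,\alpha}$ solution, $\omega\cdot\tau=0$ on the edge at all times. Along a trajectory in the edge, $D_t\tau=(u\cdot\tau)\kappa$. By Lemma \ref{flow} and \eqref{stretch},
\begin{equation}\label{necessary}
0=D_t(\omega\cdot\tau)=2(u\cdot\tau)(\omega\cdot\kappa).
\end{equation}
Together with \eqref{rimid}, this proves the converse in Theorem \ref{cylinder}(1).

To violate \eqref{necessary} at $t=0$, write $\Omega=\{y_1,y_2>0\}$ near $x_0$. Let $\chi$ be a cutoff equal to $1$ near $x_0$, and set
$$u_0=\nabla\big(\chi\,y_1(1+b_1y_1+b_2y_2)\big)\times\nabla y_2.$$
This is a smooth datum. Near $x_0$ it equals $(1+2b_1y_1+b_2y_2)\nabla y_1\times\nabla y_2$. Thus $u_0\cdot\tau\ne0$ at $x_0$, and varying $b\in\R^2$ changes $\omega_0(x_0)$ by an arbitrary vector of $\tau^\perp$. We choose $b$ so that $\omega_0\cdot\kappa\neq0$ at $x_0$.
\end{proof}

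\begin{proof}[Cases (b) and (c)]
Here the datum will be compactly supported in $\Omega$. In case (b), put $\sigma=0$. In case (c), the values of $\theta$ on the edge form an interval other than $\{\pi/2\}$, with supremum at least $\pi/2$. So we can choose $x_0$ on the edge with
$$\sigma:=\pi/\theta(x_0)<2+\alpha,\qquad\sigma\neq2.$$
Decreasing $\alpha$ slightly only strengthens the conclusion. We may therefore assume also that $2+\alpha$ is not an exponent of the wedge $K$ at $x_0$. Take $x_0=0$, and fix $\delta$ small enough for Proposition \ref{apriori}. We also require that at all edge points in $\overline{B_{2\delta}}$, the number $2+\alpha$ is not an exponent and, in case (b), $\varpi\neq0$.

\smallskip
\noindent\textit{Step 1: The data.}
Let $\mathrm K_\sigma$ be the modified Bessel function of the second kind, and let $0\le\chi\in C_c^\infty(0,\infty)$ be nonzero. On $K$ define
$$Z=\cos(\sigma\vartheta)\int_0^\infty\chi(m)\,\mathrm K_\sigma(mr)\cos(ms)\,dm.$$
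This function is harmonic, has zero Neumann data on the faces, and satisfies
$$|Z|+r|\nabla Z|\le C_N(1+r+|s|)^{-N}\,r^{-\sigma}(1+|\log r|)\qquad\text{for all }N.$$
It is not affine, so $D^2Z(\xi_0)(e,e)\ne0$ for some $\xi_0\in K$ and some unit vector $e$. Let $U=e\times\nabla\eta$, where $\eta$ is a radial bump concentrated at $\xi_0$. Then $\int U\otimes U$ is a positive multiple of $I-e\otimes e$. Since $\Delta Z=0$, a sufficiently concentrated bump gives
\begin{equation}\label{pairing}
\int_KfZ=-\int_KD^2Z(U,U)\ne0,\qquad f:=-\dv\dv(U\otimes U).
\end{equation}
For small $\epsilon$, $u_0^\epsilon=U(\cdot/\epsilon)$ is a datum in $C_c^\infty(\Omega)$. Suppose that each of these data has a $C^{1,\alpha}$ solution $u^\epsilon$, on a time interval that may depend on $\epsilon$.

\smallskip
\noindent\textit{Step 2: The initial pressure is regular.}
Let $p^\epsilon$ have mean zero, with $\nabla p^\epsilon=-\QQ(u_0^\epsilon\cdot\nabla u_0^\epsilon)$. Fix $\epsilon$ and an edge point $x_1\in\overline{B_{2\delta}}$. By Lemma \ref{flow}, the vorticity vanishes for a short time in a fixed neighborhood of $x_1$. There $u^\epsilon(t)=\nabla\phi(t)$, where $\phi(t)\in C^{2,\alpha}$ is harmonic with zero Neumann data.

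Since $\partial_tu^\epsilon=-\PP(u^\epsilon\cdot\nabla u^\epsilon)$ is continuous in $L^2$, we have $\phi(t)/t\to-p^\epsilon$ in $H^1$ near $x_1$ as $t\to0$, after adjusting constants. By Proposition \ref{apriori}, $\phi(t)/t$ is bounded in $C^{2,\alpha}$ near $x_1$. Hence $p^\epsilon$ is $C^{2,\alpha}$ near $x_1$. In case (b), \eqref{twist} gives $u^\epsilon\cdot\tau=0$ near $x_1$ on the edge, and so $\partial_\tau p^\epsilon=0$ there.

Away from the edge, classical regularity applies. So $p^\epsilon\in C^{2,\alpha}(\overline{\Omega\cap B_{2\delta}})$. We have $\Delta p^\epsilon=\epsilon^{-2}f(\cdot/\epsilon)$, $\partial_\nu p^\epsilon=0$, and $\|p^\epsilon\|_{L^2}\le C$. A second use of Proposition \ref{apriori} gives
$$\|p^\epsilon\|_{C^{2,\alpha}(\Omega\cap B_\delta)}\le C\epsilon^{-2-\alpha},$$
with $C$ independent of $\epsilon$.

\smallskip
\noindent\textit{Step 3: Passage to the wedge.}
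Let $P^\epsilon$ be the second-order Taylor polynomial of $p^\epsilon$ at $0$, and put $q^\epsilon(\xi)=(p^\epsilon-P^\epsilon)(\epsilon\xi)$. Then $[D^2q^\epsilon]_{C^\alpha}\le C$ and $\Delta q^\epsilon=f$. On each face, the smooth function $\partial_\nu P^\epsilon$ vanishes at $0$ together with its first derivatives, so it is $O(\epsilon^{-2-\alpha}|x|^2)$. Thus the Neumann data of $q^\epsilon$ are $O(\epsilon^{1-\alpha}|\xi|^2)$.

After straightening the boundary, a subsequence converges locally in $C^2$ to a function $q$ on $\overline K$ with
$$\Delta q=f,\qquad\partial_\nu q=0,\qquad[D^2q]_{C^\alpha}\le C.$$
In case (b), $p^\epsilon$ is constant along the edge near $0$, so $P^\epsilon-p^\epsilon=O(\epsilon^{-2-\alpha}|x|^3)$ there. Hence $q=0$ on the axis in this case.

\smallskip
\noindent\textit{Step 4: The contradiction.}
Let $q_\sigma(r,s)=\int_0^\theta q\cos(\sigma\vartheta)\,d\vartheta$. By the two Neumann conditions, the components of $\nabla q$ transverse to the axis vanish on it. The value of $q$ on the axis does not contribute to $q_\sigma$: in case (c) the cosine has mean zero, and in case (b) that value is zero. Therefore
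$$|q_\sigma|+r|\partial_rq_\sigma|=O(r^2)\qquad(r\to0),$$
with constants growing at most polynomially in $s$.

If $\sigma>2$, the wedge is acute. The Neumann conditions then make $e_1,e_2$ non-orthogonal eigenvectors of the transverse Hessian of $q$ on the axis. So this Hessian is scalar, and the bound improves to $O(r^{2+\alpha})$.

In every case the power of $r$ exceeds $\sigma$. Apply Green's formula to $q$ and $Z$ on $K\cap\{r>r_0\}$ and let $r_0\to0$. The boundary terms vanish in the limit, so $\int_KfZ=0$. This contradicts \eqref{pairing}.
\end{proof}

The proof of Theorem \ref{main} is complete.

\subsection{Unbounded Vorticity in the Circular Cylinder}

\begin{proof}[Proof of Theorem \ref{cylinder}(2)]
Suppose $u$ is a weak solution with bounded vorticity. Constants may depend on $u$, but not on the small radius $\rho$ used below. We show that the accumulated strain at the rim is bounded at all scales, and then that the vorticity equation makes it unbounded.

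\smallskip
\noindent\textit{Step 1: Reduction to the meridian plane.}
By Theorem \ref{divcurl}(1) and Proposition \ref{campanato}, $\|\nabla u(t)\|_{L^q}\le Cq$ for $q\geq2$. So $u$ is continuous, and log-Lipschitz in space. The squared $L^2$ distance $E$ between two such solutions obeys $E'\le CqE^{1-1/q}$, which gives uniqueness by Yudovich's argument \cite{Yud}. Hence $u$ is axisymmetric.

Use the coordinates $\xi=(x,y)=(z,1-r)$, so that the lower rim is the corner of a quadrant. Set
$$b=(u_z,-u_r),\qquad\zeta=\partial_xb_2-\partial_yb_1=-\omega_\varphi,\qquad\Theta=(ru_\varphi)^2.$$
The field $b$ is tangent to both axes, and near the corner
\begin{equation}\label{axi}
\dv b=\frac{b_2}r,\qquad\partial_t\Theta+b\cdot\nabla\Theta=0,\qquad\partial_t\zeta+\dv(b\zeta)=-\frac{\partial_x\Theta}{r^3}.
\end{equation}
Since $|\nabla(ru_\varphi)|\le r|\omega|$, the function $\Theta$ is uniformly Lipschitz. It is constant along trajectories. The quantity $\zeta/r$ is transported with a bounded source and zero initial value, so $|\zeta|\le Ct$ near the corner for small $t$ (see \cite{DL}). By hypothesis,
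$$\Theta(0,\xi)=\Theta_*+m_1x+m_2y+O(|\xi|^2),\qquad m_1m_2\neq0.$$

\smallskip
\noindent\textit{Step 2: The strain at scale $\rho$.}
By Theorem \ref{divcurl}(1), Proposition \ref{campanato} with $q=4$, and Morrey's inequality, $b$ is within $O(\rho)$ of an affine field on $\{|\xi|\le\rho\}$. By tangency, the constant term of this field is $O(\rho)$ and its off-diagonal entries are $O(1)$. Its trace is $O(1)$ by the divergence theorem. So with $a_\rho(t)=-b_1(t,\rho,0)/\rho$, for every $R\ge1$ and small $\rho$,
\begin{equation}\label{strain}
|b(t,\xi)-a_\rho(t)(-x,y)|\le C_R\,\rho\qquad\text{for }|\xi|\le R\rho.
\end{equation}

Extend $b$ across both axes by reflection, and identify $\xi$ with $x+iy$. Then $2\bar\partial(b_1-ib_2)=\dv b-i\zeta$. Apply the Cauchy--Green formula to $(b_1-ib_2)\xi^{-2}$ on an annulus $\rho<|\xi|<\rho_0$, with $\rho_0$ fixed. Using \eqref{strain} and $|\dv b|\le C|\xi|^{1/2}$, we obtain
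\begin{equation}\label{key}
a_\rho(t)=-\frac4\pi\int_{\substack{x,y>0\\ \rho<|\xi|<\rho_0}}\frac{xy}{|\xi|^4}\,\zeta(t,\xi)\,d\xi+O(1).
\end{equation}

\smallskip
\noindent\textit{Step 3: The accumulated strain is bounded.}
Let
$$\Lambda(t)=\int_0^ta_\rho(s)\,ds,\qquad L(t)=\operatorname{diag}\big(e^{-\Lambda(t)},e^{\Lambda(t)}\big).$$
The corner is fixed by the flow, and the trajectories from $(\rho,0)$ and $(0,\rho)$ stay on the axes. They carry values of $\Theta$ that differ from $\Theta_*$ by at least a fixed multiple of $\rho$. As $\Theta$ is Lipschitz, they stay at distance at least $c_1\rho$ from the corner, for some $c_1\in(0,1)$.

Define $M$ by $e^{-M}=c_1/2$, and take $R=3e^{4M}$ in \eqref{strain}. As long as $|\Lambda|\le M$ and a trajectory $\xi(t)$ stays in $B_{R\rho}$,
\begin{equation}\label{drift}
\Big|\frac d{dt}\big(L^{-1}\xi\big)\Big|\le C_2\rho.
\end{equation}
Fix a small $t_0\le1/(2C_2)$, independent of $\rho$. Suppose $|\Lambda|$ first reaches $M$ at a time $t\le t_0$. By \eqref{drift}, one of the two trajectories is then within $\frac32e^{-M}\rho<c_1\rho$ of the corner, which is impossible. Therefore
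\begin{equation}\label{bounded}
\Big|\int_0^ta_\rho(s)\,ds\Big|<M\qquad\text{for }t\le t_0\text{ and all small }\rho.
\end{equation}
Following trajectories backward with \eqref{drift}, we find for $t\le t_0$ and $|\xi|\le2e^{2M}\rho$ that
\begin{equation}\label{Theta}
\Theta(t,\xi)=\Theta_*+m_1e^{\Lambda}x+m_2e^{-\Lambda}y+O(t\rho+\rho^2).
\end{equation}

\smallskip
\noindent\textit{Step 4: Every scale produces strain of the same sign.}
Choose $0\le\eta\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\eta(2^j\,\cdot)=1$. On the quadrant, set
$$\psi(\xi)=\eta(|\xi|/\rho)\frac{xy}{|\xi|^4},\qquad\psi_s(\xi)=\psi\big(L(t)L(s)^{-1}\xi\big)\quad(0\le s\le t\le t_0).$$
The function $\psi_s$ vanishes on the axes, is supported in $\{|\xi|\le2e^{2M}\rho\}$, and is transported by $a_\rho(s)(-x,y)$. Moreover $\|\nabla\psi_s\|_{L^1}\le C/\rho$, and $\int\psi_s=c_3>0$ is independent of $s$ and $\rho$. Testing \eqref{axi} with $\psi_s$ gives
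$$\int\zeta(t)\psi=\int_0^t\!\!\int\Big(\zeta\,\big(b-a_\rho(-x,y)\big)\cdot\nabla\psi_s-r^{-3}\psi_s\,\partial_x\Theta\Big)\,d\xi\,ds.$$
The first term is $O(t^2)$, by \eqref{strain} and $|\zeta(s)|\le Cs$. In the second we insert \eqref{Theta} and integrate the remainder by parts in $x$. The result is
$$\int\zeta(t)\psi=-m_1c_3\int_0^te^{\Lambda(s)}\,ds+O(t^2+t\rho).$$
Since $e^\Lambda\ge e^{-M}$, there are $t_1\in(0,t_0]$ and $c_4>0$ such that $-\operatorname{sgn}(m_1)\int\zeta(t)\psi\ge c_4t$ for $t\le t_1$ and all small $\rho$. Summing over dyadic $\rho$ in \eqref{key}, we obtain
$$\operatorname{sgn}(m_1)\,a_{2^{-n}}(t)\ge c_4\,t\,n-C\qquad(t\le t_1).$$
Integrating in time and letting $n\to\infty$ contradicts \eqref{bounded}.
\end{proof}

\section{Blow-up at a Vertex}

\begin{proof}[Proof of Theorem \ref{blowup}]
A $C^1$ tangent field vanishes at $x_*$ and is parallel to the three edges meeting there. So its gradient at $x_*$ is diagonal in the basis of edge directions. Let $A_i(t)$ be the diagonal entries of $\nabla u(t,x_*)$, labeled so that $A_i(0)=a_i$. They are real and sum to zero.

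The same observation applies to $F(u)$, whose gradient at $x_*$ is $-D^2p(x_*)$. This matrix is symmetric, so it is also diagonal in the dual basis, which consists of multiples of the normals $\nu_1,\nu_2,\nu_3$. Non-orthogonal eigenvectors of a symmetric matrix have the same eigenvalue. At least two of the three pairs of normals are non-orthogonal, so $D^2p(t,x_*)=-\gamma(t)I$ for a continuous function $\gamma$. At the fixed point $x_*$, \eqref{riccati} becomes
$$A_i'+A_i^2=\gamma(t),\qquad i=1,2,3.$$

Let $l_i=\exp\int_0^tA_i$. Then $l_i>0$, $l_1l_2l_3=1$, and $l_i''=\gamma l_i$. Hence $l_i=g_1+a_ig_2$, where $g_1,g_2$ solve $g''=\gamma g$ with Cauchy data $(1,0)$ and $(0,1)$. Note that $g_1=\frac13\sum_il_i>0$. Put $s=g_2/g_1$. The Wronskian equals $1$ and $g_1^3\prod_i(1+a_is)=1$, so
$$s'=g_1^{-2}=\prod_{i=1}^3(1+a_is)^{2/3},\qquad s(0)=0.$$
If $a_1<a_2$, then $a_1<0$, and $l_1>0$ forces $s(t)<1/|a_1|$ for all $t<T^*$. Separating variables gives \eqref{lifespan}. The integral converges because only one factor vanishes at the upper limit.

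The condition $a_1<a_2$ is open. To prove density, write $\Omega=\{y_1,y_2,y_3>0\}$ near $x_*$, and let $\chi$ be a cutoff with $\chi(x_*)=1$. Then
$$w=\nabla(\chi y_1y_3)\times\nabla y_2$$
is a smooth datum. The diagonal entries of $\nabla w(x_*)$ are $(-J,0,J)$, where $J=\det Dy(x_*)\neq0$. For any datum $u_0$, the gradient of $u_0+\epsilon w$ at $x_*$ thus has distinct eigenvalues for all but at most three values of $\epsilon$.

Finally, consider a tetrahedron without obtuse dihedral angles, and join two faces when they meet at an acute angle. The four normals, weighted by the areas of the faces, sum to zero, and any three are independent. So they cannot be split into two mutually orthogonal families, and the graph is connected. It therefore contains a path through three faces. These faces meet at a vertex of the required kind.
\end{proof}

In a tetrahedron one can take $\chi,y_1,y_2,y_3$ to be the barycentric coordinates. Then $w$ is a quadratic polynomial datum with $T^*\le|J|^{-1}\int_0^1(1-s^2)^{-2/3}\,ds$.

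\section{Appendix}

The following estimate holds for any opening, because the function is assumed to be regular in advance.

\begin{prop}[\textbf{A Priori Estimate}]\label{apriori}
Let $0$ be an edge point of a curvilinear polyhedron $\Omega$, and let $0<\alpha<1$. Suppose that $2+\alpha$ is not an exponent of the wedge $K$ at $0$. For every sufficiently small $\delta$ there is a constant $C$ such that
$$\|\phi\|_{C^{2,\alpha}(\Omega\cap B_\delta)}\le C\big(\|\Delta\phi\|_{C^\alpha(\Omega\cap B_{2\delta})}+\|\phi\|_{L^2(\Omega\cap B_{2\delta})}\big)$$
for all $\phi\in C^{2,\alpha}(\overline{\Omega\cap B_{2\delta}})$ with $\partial_\nu\phi=0$ on the faces.
\end{prop}

\begin{proof}
Following \cite{Sim}, we first show that for compactly supported $\phi\in C^{2,\alpha}(\overline K)$,
\begin{equation}\label{flat}
[D^2\phi]_{C^\alpha}\le C\Big([\Delta\phi]_{C^\alpha}+\sum_{i=1}^2[\nabla_{\rm tan}\partial_{\nu_i}\phi]_{C^\alpha(\text{face }i)}\Big).
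\end{equation}
If not, there are $\phi_n$ for which the left side equals $1$ and the right side tends to $0$. By scaling, we may assume that $D^2\phi_n$ differs by at least $\frac12$ between two points at distance $1$. Translate one of these points to the origin and subtract the second-order Taylor polynomial there. A subsequence converges to a function $q$ on $\R^3$, a half-space, or a translate of $K$. The limit has $[D^2q]_{C^\alpha}\le1$, nonconstant Hessian, constant Laplacian, and affine Neumann data on each face.

Move the origin to an apex of the limiting cone and subtract the Taylor polynomial again. Then $q$ is harmonic with zero Neumann data, and $|q|\le C|\xi|^{2+\alpha}$ for all $\xi$. Letting $|\xi|\to0$ and $|\xi|\to\infty$ in \eqref{expansion} shows that $c_j=0$ unless $\lambda_j=2+\alpha$. None of the three cones has this exponent. So $q=0$, a contradiction, and \eqref{flat} is proved.

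In the chart $Y$, the operators $\Delta$ and $\partial_\nu$ have smooth coefficients, and their principal parts at $0$ are the flat ones. Freeze the coefficients and use the interpolation inequality $\|\phi\|_{C^2}\le\epsilon\|\phi\|_{C^{2,\alpha}}+C\epsilon^{-N}\|\phi\|_{L^2}$. For small $\delta$ and $\phi$ supported in $B_{2\delta}$, \eqref{flat} then gives
$$\|\phi\|_{C^{2,\alpha}}\le C\Big(\|\Delta\phi\|_{C^\alpha}+\sum_{i=1}^2\|\partial_{\nu_i}\phi\|_{C^{1,\alpha}}+\|\phi\|_{L^2}\Big).$$
For $\phi$ as in the statement, apply this to cutoffs of $\phi$ and interpolate once more. With $\Phi(\rho)=\|\phi\|_{C^{2,\alpha}(\Omega\cap B_\rho)}$, we get
$$\Phi(\rho)\le\tfrac12\Phi(\rho')+C(\rho'-\rho)^{-N'}\big(\|\Delta\phi\|_{C^\alpha}+\|\phi\|_{L^2}\big),\qquad\delta\le\rho<\rho'\le2\delta.$$
Since $\Phi(2\delta)<\infty$, the standard iteration over an increasing sequence of radii removes the first term on the right.
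\end{proof}

\end{document}
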